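# Dimension-Free Descriptions Are Nearly Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dimension-free descriptions of Levin and Chandrasekaran are equivariant and use tensors of bounded order, whereas a general semidefinite description may ignore the symmetry of the set it describes. We prove that ignoring symmetry gains little. Let a compact convex set of tensors of fixed order over $\mathbb R^n$ be invariant under a classical Weyl group or the orthogonal group. If it has any semidefinite description of size $r$, then it is approximated to any fixed relative accuracy by an equivariant description using tensors of order $O(\log r\,(\log\log r)^2\log n)$. Thus polynomial size becomes at worst quasi-polynomial. The same holds for relaxations, where we show that a quasi-polynomial loss is unavoidable. This establishes an approximate semidefinite form of Yannakakis's expectation that asymmetry does not help much. We derive two consequences. First, the sum-of-squares hierarchy on the group is nearly optimal among all semidefinite relaxations of every such invariant problem. Second, a convex graph invariant with a small semidefinite description, symmetric or not, is approximately determined by the Weisfeiler–Leman algorithm of polylogarithmic dimension.

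## 1 Introduction

Many convex sets in optimization are defined in every dimension and are invariant under relabelling or rotation of coordinates. Examples include the cut and traveling salesman polytopes and the unit balls of tensor norms. Levin and Chandrasekaran [1] formalized descriptions of such sets that can be instantiated in every dimension. They asked how to construct dimension-free approximations systematically, and how small such descriptions can be [1, §7]. Their descriptions are equivariant, and this restriction can be costly.

**Example 1.1.** The following sets have small descriptions that break symmetry.

(a) The permutahedron has a linear description of size $O(n\log n)$ [3]. Symmetric linear descriptions have size $\Omega(n^2)$ [4].

(b) The polytope of matchings with $\lfloor\log n\rfloor$ edges has a linear description of polynomial size. Symmetric linear descriptions have size $n^{\Omega(\log n)}$ [5].

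(c) The parity polytope has a linear description of polynomial size [2]. Semidefinite descriptions equivariant under even-signed permutations have exponential size [6].

Yannakakis [2] expected that asymmetry does not help much, and these examples show that for exact descriptions it can. We prove that if a small error is allowed, its advantage over equivariant semidefinite descriptions is at most quasi-polynomial.

### 1.1 Our Contributions

Let $\mathsf G_n$ be the group $\mathsf S_n$ of permutation matrices, $\mathsf B_n$ of signed permutations, $\mathsf D_n$ of even-signed permutations, or $\mathsf O_n$ of orthogonal matrices, with $n\ge2$. A representation has *degree at most $k$* if it embeds in a direct sum of copies of $(\mathbb R\oplus\mathbb R^n)^{\otimes k}$. For instance, weighted graphs form a representation of $\mathsf S_n$ of degree at most two.

**Definition 1.2 (Semidefinite descriptions).** A *semidefinite description* of $\mathcal K\subseteq\mathbb V$ is an identity
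$$\mathcal K=\{x\in\mathbb V:\ \exists y\in\mathbb W\text{ s.t. }Ax+By+u\in\mathrm{Sym}^2_+(\mathbb E)\times\{0\}\},$$
where $A,B$ are linear maps into $\mathrm{Sym}^2(\mathbb E)\oplus\mathbb U$ and $u$ is a vector in this space. Its *size* is $\dim\mathbb E$. It is *equivariant* if all four spaces are orthogonal representations, $A$ and $B$ are equivariant, and $u$ is invariant. Its *degree* is then the largest of the degrees of $\mathbb V,\mathbb W,\mathbb E,\mathbb U$.

A linear description with $r$ inequalities is a semidefinite description of size $r$.

#### 1.1.1 Symmetrizing Arbitrary Descriptions

To cover relaxations as well as exact descriptions, we consider a set $\mathcal S$ lying between two invariant sets. Neither $\mathcal S$ nor its description needs to have any symmetry.

**Theorem 1.3 (Symmetrization).** *For each $k\ge1$ there is a constant $c_k$ with the following property. Let $\mathbb V$ be a $\mathsf G_n$-representation of degree at most $k$, and let $\mathcal C\subseteq\mathcal C'$ be nonempty compact convex invariant subsets. Suppose some set $\mathcal S$ with $\mathcal C\subseteq\mathcal S\subseteq\mathcal C'$ has a semidefinite description of size $r\ge2$. For $0<\varepsilon\le1/2$, put*
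$$L=\log(4r/\varepsilon),\qquad d=\big\lceil c_k\,\varepsilon^{-2}L(\log L)^2\log n\big\rceil. \tag{1}$$

*(a) There is a set $\mathcal K$ with an equivariant description of degree at most $d$ and size $n^{O(d)}$ such that*
$$\mathcal C\subseteq\mathcal K\subseteq\mathcal C'+\varepsilon(\mathcal C'-\mathcal C').$$

*(b) Let $\xi\in\mathcal C$, and let $f$ be affine with $0\le f\le1$ on $\mathcal C'$. Then the function $g\mapsto f(g\xi)+\varepsilon$ on $\mathsf G_n$ is a sum of squares of polynomials of degree at most $d$ in the entries of $g$.*

Here $\mathcal C'-\mathcal C'$ is the set of differences, so the error in each direction is $\varepsilon$ times the width of $\mathcal C'$. If $\mathcal C'=-\mathcal C'$, the outer set in (a) is $(1+2\varepsilon)\mathcal C'$. Theorem 4.2 gives a version for compact Lie groups in general.

Part (b) replaces an unknown relaxation by an explicit one. Many problems, including traveling salesman, bisection and quadratic assignment, optimize a linear function over an orbit. Suppose that some bounded relaxation of size $r$ confines an objective and all its relabellings to an interval. Take $\mathcal C'$ to be the closed convex hull of $\mathsf G_n\mathcal S$. Then sums of squares of polynomials of degree $d$ certify the same interval, up to $\varepsilon$ times its length.

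In [1], a sequence of equivariant descriptions is called *dimension-free* if the data $A_n,B_n,u_n$ are the orthogonal projections of the data in dimension $n+1$. One such sequence suffices for an entire range of dimensions.

**Corollary 1.4.** *Let $\mathsf G_n$ be $\mathsf S_n$, $\mathsf B_n$ or $\mathsf O_n$. Let $\mathbb V_n$ be a fixed direct sum of tensor powers of $\mathbb R^n$ of order at most $k$, with embeddings by zero-padding. Suppose that for $2\le n\le N$ the nonempty compact convex invariant set $\mathcal C_n\subseteq\mathbb V_n$ has a semidefinite description of size at most $r$, and let $d$ be given by (1) with $n=N$. Then there is one dimension-free description, with description spaces generated in degree $O(d)$, whose sets satisfy*
$$\mathcal C_n\subseteq\mathcal K_n\subseteq\mathcal C_n+\varepsilon(\mathcal C_n-\mathcal C_n)\qquad(2\le n\le N).$$
*Its size in these dimensions is $N^{O(d)}$.*

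#### 1.1.2 Convex Graph Invariants

Let $\mathbb V$ be a sum of copies of $(\mathbb R^n)^{\otimes k}$. We view $X\in\mathbb V$ as a structure on $[n]$ whose $k$-tuples are colored by their weights. Write $X\equiv_qX'$ if the two structures satisfy the same sentences of $q$-variable counting logic. For graphs, this means that the $(q-1)$-dimensional Weisfeiler–Leman algorithm does not distinguish them [17]. We denote support functions by $h$.

**Theorem 1.5.** *In the setting of Theorem 1.3, with this $\mathbb V$ and $\mathsf G_n=\mathsf S_n$, if $X\equiv_{3d}X'$ then*
$$h_{\mathcal C}(X)\le h_{\mathcal C'}(X')+\varepsilon\big(h_{\mathcal C'}(X')+h_{\mathcal C'}(-X')\big).$$

Thus, for any problem invariant under relabelling, two indistinguishable instances with different optimal values give a lower bound against all semidefinite relaxations. For fixed $\varepsilon$, a pair that violates this inequality and satisfies $X\equiv_{\Omega(n)}X'$ forces $r\ge\exp(\Omega(n/\log^3n))$.

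#### 1.1.3 Limits of Symmetrization

Example 1.1(c) shows that Theorem 1.3 has no exact version for $\mathsf D_n$. The growth from polynomial to quasi-polynomial size is also necessary.

**Proposition 1.6.** *For infinitely many $n$ there are sets $\mathcal C\subseteq\mathcal S\subseteq\mathcal C'$ as in Theorem 1.3, with $\mathsf G_n=\mathsf S_n$, $k=3$ and $r=O(n^3)$, with the following property. Every equivariant description of a set between $\mathcal C$ and $\mathcal C'+\frac14(\mathcal C'-\mathcal C')$ has degree $\Omega(\log n)$ and size $n^{\Omega(\log n)}$.*

For polynomial $r$ our upper bound on the degree is $O((\log n\log\log n)^2)$. We do not close this gap.

### 1.2 Related Work

**Lower bounds for general descriptions.** Superpolynomial lower bounds without symmetry were proved by Fiorini et al. [7] and Rothvoss [8] for linear descriptions, and by Lee, Raghavendra and Steurer [9] for semidefinite ones. The closest predecessor of Theorem 1.3 is the result of [9] that sums of squares are optimal among polynomial-size relaxations of constraint satisfaction problems. Linear analogues appear in [10, 11]. These reductions plant a small instance in a larger one, whereas ours works in a single dimension and uses only invariance.

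Recently, Kothari and Lin [12] proved exponential semidefinite lower bounds for constraint satisfaction problems, and OpenAI [13] proved one for the perfect matching polytope. Our theorem applies to every invariant convex set of bounded degree, but it does not subsume these results. It loses logarithmic factors in the exponent, and it says nothing at the accuracy needed for the matching polytope.

**Symmetric descriptions.** Equivariant semidefinite descriptions are related to sums of squares in [6, 14]. Symmetric programs and semidefinite hierarchies are related to counting logic in [18, 19]. Lemma 5.1 is a version of this known connection. Theorem 1.5 is new in that it assumes no symmetry of the description.

**Techniques.** We use the factorization theorem of [7, 15] and a rescaling in the spirit of [16]. Approximating the factors by low-degree squares is the strategy of [9]. Our main technical result, Theorem 3.1, achieves exponentially small error after applying noise. Its proof borrows complex-time estimates for semigroups [21, 22], the slicing of a Dirichlet form into levels [23], and Hoeffding's orthogonal decomposition.

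### 1.3 Notation and Basics

Integrals over a compact group $\mathsf G$ are with respect to Haar probability measure. For matrix- or operator-valued functions, $\|\cdot\|_p$ is the $L^p$ norm of the pointwise Hilbert–Schmidt norm, and $\mathrm{dist}_p$ is the associated distance. Matrix inequalities between functions hold pointwise. Irreducible representations are complex, and their degree refers to complexified tensor spaces.

## 2 Background on Random Walks on Groups

**Definition 2.1 (Noise).** Let $\mathsf G$ be a compact Lie group, possibly finite. A *noise* on $\mathsf G$ is a convolution semigroup $(\mu_t)_{t\ge0}$ of probability measures invariant under inversion and conjugation, such that
$$T_tF(g)=\int F(g\sigma)\,d\mu_t(\sigma)$$
acts on the matrix coefficients of each irreducible $\pi$ as $e^{-t\lambda(\pi)}$, for some $\lambda(\pi)\ge0$. Let $\mathcal E_\lambda\subseteq L^2(\mathsf G)$ be the corresponding real eigenspaces. We call $t_*$ a *mixing time* if
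$$\sum_\lambda e^{-t_*\lambda}\dim\mathcal E_\lambda\le2. \tag{2}$$

The operators $T_t$ are self-adjoint, commute with left and right translations, and contract every $L^p$. We also write $T_t=\int\sigma\,d\mu_t(\sigma)$ for the operator on a representation.

Let $F_\lambda$ be the component of $F$ in $\mathcal E_\lambda$. The kernel of this projection is bounded by its constant diagonal value $\dim\mathcal E_\lambda$, so
$$\|F_\lambda\|_\infty\le\dim\mathcal E_\lambda\cdot\|F\|_1. \tag{3}$$
Put $\mathcal P_D=\bigoplus_{\lambda\le D}\mathcal E_\lambda$. By (2), $\dim\mathcal P_D\le2e^{t_*D}$.

**Proposition 2.2.** *Each $\mathsf G_n$ has a noise with the following properties.*

*(a) $\deg\pi\le\lambda(\pi)$ for every $\pi$, and $t_*=3\log(n+1)$ is a mixing time.*

*(b) If $\deg\pi\le k$, then $\lambda(\pi)\le10k^2$.*

*(c) For each $k$ there is $b_k$, independent of $n$, with the following property. For $t\le1/b_k$ there are positive measures $\nu_+,\nu_-$ of masses $1+\eta$ and $\eta$, with $\eta\le b_kt$, such that $T_t^{-1}=\int\sigma\,d(\nu_+-\nu_-)(\sigma)$ on every representation of degree at most $k$.*

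*Proof.* We use the standard descriptions of the irreducibles and their central characters [24, 25].

*Weyl groups.* At total rate $2(n-1)$, apply a uniformly random reflection of $\mathsf G_n$ that exchanges two coordinate axes. For $\mathsf B_n$, also flip each sign at rate one.

Every irreducible of $\mathsf G_n$ is a constituent of an irreducible of $\mathsf B_n$, indexed by partitions $(\alpha,\beta)$ with $|\alpha|+|\beta|=n$. We may take $\beta=\varnothing$ for $\mathsf S_n$ and $\alpha_1\ge\beta_1$ for $\mathsf D_n$. The representation $(\alpha,\beta)$ has a vector fixed by $\mathsf B_{\alpha_1}$. It therefore occurs in the permutation representation on $(n-\alpha_1)$-tuples of signed coordinates, and has degree at most $2(n-\alpha_1)$.

The average of our reflections acts on it by the scalar
$$\frac{\sum_i\alpha_i(\alpha_i-2i+1)+\sum_i\beta_i(\beta_i-2i+1)}{n(n-1)}\le\frac{\max(\alpha_1,\beta_1)-1}{n-1}.$$
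Hence the reflections contribute at least $2(n-\max(\alpha_1,\beta_1))$ to $\lambda$. For $\mathsf B_n$ the sign flips contribute a further $2|\beta|$. In all cases $\lambda\ge2(n-\alpha_1)\ge\deg\pi$. A basis tensor of order $k$ is moved at rate at most $5k$, so $\lambda\le10k$ in degree at most $k$.

*The orthogonal group.* Run Brownian motion on $\mathsf{SO}_n$, with its speed chosen so that it contributes
$$\frac4n\sum_{i\le n/2}w_i(w_i+n-2i)$$
to $\lambda$ on the highest weight $w$. Also apply uniformly random reflections at rate $n/2$.

Put $j=\sum_i|w_i|$. The Brownian contribution is at least $\frac4n\sum_i|w_i|(n-2i+1)\ge2j$, by Chebyshev's sum inequality. An irreducible of $\mathsf O_n$ containing the highest weight $w$ is $\pi_0$ or $\det\otimes\pi_0$, where $\deg\pi_0\le j$. In the first case $\lambda\ge\deg\pi$ follows.

For commuting projections $\Pi_i$ we have $\prod_i(I-2\Pi_i)\succeq I-2\sum_i\Pi_i$. So the average reflection is at least $1-2j/n$ in degree at most $j$. The reflections therefore contribute at least $n-j$ on $\det\otimes\pi_0$, and $\lambda\ge n+j\ge\deg\pi$ in the second case too. In degree at most $k$, the two contributions are at most $4k(k+n)/n$ and $k$. This proves (b).

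*Mixing.* The matrix coefficients of irreducibles of degree $j$ span a space of dimension at most $(n+1)^{2j}$. The sum in (2) is thus at most $\sum_{j\ge0}(n+1)^{-j}\le2$.

*Inversion.* Each $\mathsf G_n$ contains $\mathsf S_n$, and the entries of an $\mathsf S_n$-equivariant map between tensor spaces depend only on the equality pattern of the indices. Hence the number of irreducibles of degree at most $k$ is bounded independently of $n$. Let $p$ be the polynomial interpolating $-\log z$ at the corresponding points $e^{-\lambda}\in[e^{-10k^2},1]$. By Newton's interpolation formula, the sum of the absolute values of its coefficients is bounded by a constant $a_k\ge1$. Also $p(1)=0$.

In degree at most $k$ we have $T_t^{-1}=\exp(t\,p(T_1))$. This is integration against a signed measure of total mass one and total variation at most $e^{a_kt}$. So (c) holds with $b_k=a_k$. ∎

## 3 Structural Results on Positive Semidefinite Functions

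Fix a noise on $\mathsf G$ with mixing time $t_*$. Let $\Sigma_D$ be the cone generated by the functions $ww^\top$ with $w\in\mathcal P_D\otimes\mathbb R^r$. It is the image of $\mathrm{Sym}^2_+(\mathcal P_D\otimes\mathbb R^r)$ under an equivariant linear map. It is closed and translation-invariant, so it is preserved by every $T_t$.

**Theorem 3.1.** *There is an absolute constant $c$ such that the following holds. Let $0<t\le t_*$, $L\ge2$ and $D\ge c\,L(\log L)^2\,t_*/t^2$. Then every measurable $M\colon\mathsf G\to\mathbb S^r$ with $0\preceq M\preceq I$ satisfies*
$$\mathrm{dist}_2(T_tM,\Sigma_D)\le2re^{-L}.$$

The idea is that noise splits a square into a sum of squares, and this splitting acts as a statistical measurement of frequency. We run a sequential test on the measurement. Accepted summands have exponentially little high-frequency content. Rejected summands are still positive semidefinite, so we take a new square root of their sum and repeat. The test is designed so that late rejections are exponentially rare at every frequency.

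### 3.1 Approximation in $L^4$

To approximate a square in $L^2$, we approximate its factor in $L^4$.

**Lemma 3.2.** *Let $F$ take values in a Hilbert space $\mathbb H$. Suppose $\|F\|_\infty\le1$ and $\sum_\lambda e^{2a\lambda}\|F_\lambda\|_2^2\le\Lambda^2$, where $0<a\le t_*$ and $\Lambda\ge1$. Then*
$$\mathrm{dist}_4(F,\mathcal P_D\otimes\mathbb H)\le2\sqrt\Lambda\,\exp\Big(-\frac{Da^2}{18t_*}\Big).$$

*Proof.* Complexify $\mathbb H$ and set $\Psi(\zeta)=\sum_\lambda e^{-(\zeta-a)\lambda}F_\lambda$ for $\operatorname{Re}\zeta\ge0$. As an $L^2$-valued function, $\Psi$ is continuous, holomorphic in the interior, and bounded by $\Lambda$. For real $\zeta\ge a$ it equals $T_{\zeta-a}F$, so its $L^\infty$ norm is at most one.

The map $\zeta=a\sin(\pi z/2)$ sends the strip $0\le\operatorname{Re}z\le1$ into this half-plane. It sends the line $\operatorname{Re}z=1$ onto $[a,\infty)$, and the middle line onto the right branch of the hyperbola $\operatorname{Re}\zeta^2=a^2/2$. Complex interpolation between $L^2$ and $L^\infty$ gives $\|\Psi(\zeta)\|_4\le\sqrt\Lambda$ on that branch.

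By duality it suffices to bound $|\langle v,F\rangle|$ for $v\perp\mathcal P_D\otimes\mathbb H$ with $\|v\|_{4/3}\le1$. We may assume $v\in L^2$, because the projection onto $\mathcal P_D$ is bounded on $L^{4/3}$. On the line $\operatorname{Re}\zeta=a+2t_*$, the bounds (2) and (3) give
$$|\langle v,\Psi(\zeta)\rangle|\le\sum_{\lambda>D}e^{-2t_*\lambda}\dim\mathcal E_\lambda\le2e^{-t_*D}.$$

Put $b=D/(9t_*)$. The function $e^{b\zeta^2}\langle v,\Psi(\zeta)\rangle$ has modulus at most $2$ on this line and at most $\sqrt\Lambda\,e^{ba^2/2}$ on the hyperbola. The point $\zeta=a$ lies in the bounded region between them. The maximum principle yields $|\langle v,F\rangle|\le2\sqrt\Lambda\,e^{-ba^2/2}$. ∎

### 3.2 Splitting a Square

Fix a step length $s>0$. A *factor* is a bounded measurable function $F$ on $\mathsf G$ whose values are linear maps from $\mathbb R^r$ to a separable Hilbert space $\mathbb H$. Define two new factors by
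$$F^0=T_sF,\qquad F^1(g)=\big(\sigma\mapsto F(g\sigma)-T_sF(g)\big),$$
where $F^1(g)$ maps into $L^2(\mu_s;\mathbb H)$. The variance identity gives
$$T_s(F^*F)=(F^0)^*F^0+(F^1)^*F^1. \tag{4}$$
Both operations commute with the projections onto the $\mathcal E_\lambda$. They multiply $\|F_\lambda\|_2^2$ by $1-p_\lambda$ and $p_\lambda$, respectively, where $p_\lambda=1-e^{-2s\lambda}$.

Iterating defines $F^\omega$ for each binary word $\omega$. For $\Omega\subseteq\{0,1\}^i$, let $F^\Omega$ be the column of the factors $F^\omega$ with $\omega\in\Omega$. Let $\Pr_\lambda$ be the law of independent letters that equal $1$ with probability $p_\lambda$. Then
$$(F^\Omega)^*F^\Omega\preceq T_{is}(F^*F),\qquad\|(F^\Omega)_\lambda\|_2^2=\Pr\nolimits_\lambda(\Omega)\,\|F_\lambda\|_2^2. \tag{5}$$

The next lemma chooses a square root for which these pieces are controlled in $L^2$.

**Lemma 3.3.** *Let $R\colon\mathsf G\to\mathbb S^r_+$ be bounded and measurable. There are a factor $F$ with $F^*F=R$ and weights $w_\lambda\ge0$ such that*
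$$\sum_\lambda w_\lambda\le2\|R\|_2^2,\qquad\sum_\lambda p_\lambda w_\lambda\le2\big(\|R\|_2^2-\|T_sR\|_2^2\big),$$
*and, for every $i$ and every $\Omega\subseteq\{0,1\}^i$,*
$$\|(F^\Omega)^*F^\Omega\|_2^2\le8\sum_\lambda\Pr\nolimits_\lambda(\Omega)\,w_\lambda.$$

*Proof.* Let $\phi(x)=\min\{1,\max\{0,x-1\}\}$. For $x\ge0$ we have $\int_0^\infty\phi(x/\tau)^2d\tau=\gamma x$, with a constant $\gamma\in[1/2,1]$. Put $G_\tau=\phi(R/\tau)$, using the functional calculus, and define
$$F=\gamma^{-1/2}(G_\tau)_{\tau>0},\qquad w_\lambda=\int_0^\infty\tau\|(G_\tau)_\lambda\|_2^2\,d\tau.$$
Here $F(g)$ maps into $L^2(\mathbb R_+;\mathbb R^r)$, and $F^*F=R$.

For $x\ge y\ge0$ we claim that
$$\int_0^\infty\tau\big(\phi(x/\tau)-\phi(y/\tau)\big)^2d\tau\le2(x-y)^2.$$
The integrand vanishes unless $y/2<\tau<x$. If $y\ge x/2$, the Lipschitz bound on $\phi$ gives at most $(x-y)^2\log4$. Otherwise the integral is at most $x^2/2\le2(x-y)^2$.

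For symmetric matrices with orthonormal eigenpairs $(x_i,e_i)$ and $(y_j,e_j')$, and any function $\psi$, we have
$$\|\psi(X)-\psi(Y)\|^2=\sum_{i,j}(\psi(x_i)-\psi(y_j))^2\langle e_i,e_j'\rangle^2.$$
Hence the claim also holds for positive semidefinite matrices in the Hilbert–Schmidt norm. Taking $Y=0$ proves the first bound of the lemma. The second follows by applying the identity
$$\sum_\lambda p_\lambda\|H_\lambda\|_2^2=\frac12\iint\|H(g)-H(g\sigma)\|^2\,d\mu_{2s}(\sigma)\,dg$$
to $H=G_\tau$ and to $H=R$.

Finally let $Y_\tau=(G_\tau^\Omega)^*G_\tau^\Omega$. By (5), $0\preceq Y_\tau\preceq I$. Therefore
$$\|(F^\Omega)^*F^\Omega\|_2^2=\frac2{\gamma^2}\iint_{\tau'<\tau}\langle Y_\tau,Y_{\tau'}\rangle\,d\tau'd\tau\le8\int_0^\infty\tau\|G_\tau^\Omega\|_2^2\,d\tau,$$
and (5) gives the last bound. ∎

### 3.3 A Sequential Test

Given $L$ and $t$ as in Theorem 3.1, set
$$J=\lceil\log_2L\rceil,\qquad m_\ell=5000J^22^\ell\quad(0\le\ell\le J),$$
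$$m=m_J,\qquad s=\frac t{2m},\qquad\kappa=\frac1{m_0}.$$
Then $m\ge10^4$ and $m=O(L(\log L)^2)$. We choose $c$ so that $D\ge576\,m\,t_*/t^2$.

**Lemma 3.4.** *Let $R\colon\mathsf G\to\mathbb S^r$ be measurable with $0\preceq R\preceq\beta I$. There are functions $Z$ and $R^{(1)},\dots,R^{(m)}$, with $0\preceq R^{(i)}\preceq\beta I$, such that*
$$T_{ms}R=Z+\sum_{i=1}^mT_{(m-i)s}R^{(i)},$$
$$\sum_{i=1}^me^{\kappa i}\|R^{(i)}\|_2\le\|R\|_2,\qquad\mathrm{dist}_2(Z,\Sigma_D)\le\beta r\,6^{-m}.$$

*Proof.* If $\|T_sR\|_2^2\le(1-\frac1{2500})\|R\|_2^2$, take $R^{(1)}=T_sR$ and let the other functions be zero. This works because $\kappa\le1/5000$. Otherwise, take $F$ and $w_\lambda$ from Lemma 3.3, so that
$$\sum_\lambda p_\lambda w_\lambda\le\tfrac2{2500}\|R\|_2^2. \tag{6}$$

Read a word in $\{0,1\}^m$ from left to right. *Reject* it at the first $\ell\in\{0,\dots,J\}$ for which the proportion of ones among its first $m_\ell$ letters exceeds
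$$\frac14+\frac\ell{4J}.$$
Let $\Omega_\ell\subseteq\{0,1\}^{m_\ell}$ be the set of prefixes rejected at stage $\ell$, and let $\Omega_*\subseteq\{0,1\}^m$ be the set of words never rejected. Define
$$R^{(m_\ell)}=(F^{\Omega_\ell})^*F^{\Omega_\ell},\qquad Z=(F^{\Omega_*})^*F^{\Omega_*},$$
and let the other $R^{(i)}$ be zero. The required decomposition follows from (4). By (5), all these functions lie between $0$ and $\beta I$.

*Rejected words.* Markov's inequality gives $\Pr_\lambda(\Omega_0)\le4p_\lambda$. Lemma 3.3 and (6) then give $\|R^{(m_0)}\|_2\le0.16\|R\|_2$.

For $\ell\ge1$, let $S_1,S_2$ count the ones in the two halves of a prefix of length $m_\ell$. A prefix in $\Omega_\ell$ passes stage $\ell-1$ and fails stage $\ell$, which forces $S_2-S_1>m_\ell/(4J)$. This difference has mean zero for every $\lambda$. Hoeffding's inequality gives
$$\Pr\nolimits_\lambda(\Omega_\ell)\le e^{-m_\ell/(8J^2)}=e^{-625\cdot2^\ell}.$$
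Hence $\|R^{(m_\ell)}\|_2\le4e^{-312\cdot2^\ell}\|R\|_2$. Since $\kappa m_\ell=2^\ell$, the weighted bound follows from
$$0.16\,e+4\sum_{\ell\ge1}e^{-311\cdot2^\ell}<1.$$

*Accepted words.* A word in $\Omega_*$ has at least $m/2$ zeros, so
$$\Pr\nolimits_\lambda(\Omega_*)\le2^m(1-p_\lambda)^{m/2}=2^me^{-t\lambda/2}.$$
Also $\|F\|_2^2\le\beta r$. By (5), the function $F^{\Omega_*}/\sqrt{\beta r}$ satisfies Lemma 3.2 with $a=t/4$ and $\Lambda=2^{m/2}$. We obtain a factor $\widetilde F$ with entries in $\mathcal P_D$ such that
$$\|F^{\Omega_*}-\widetilde F\|_4\le\rho\sqrt{\beta r},\qquad\rho=2^{1+m/4}e^{-2m}.$$

Expanding $\widetilde F$ in a basis of $\mathcal P_D$ shows that $\widetilde F^*\widetilde F$ has a positive semidefinite Gram matrix, so it lies in $\Sigma_D$. By Hölder's inequality, its $L^2$ distance from $Z$ is at most $\rho(2+\rho)\beta r\le\beta r\,6^{-m}$. ∎

**Proof (Theorem 3.1).** Put $R_0=M$. For $j=0,\dots,m-1$ in turn, apply Lemma 3.4 to $R_j$. Here, for $1\le j<2m$, we define
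$$R_j=\sum_{\substack{0\le i<m\\1\le j-i\le m}}R_i^{(j-i)}.$$
By induction $R_j\preceq2^jI$, so we use $\beta=2^j$ in round $j$. Call the resulting accepted function $Z_j$. The decompositions telescope to
$$T_tM=\sum_{j<m}T_{(m-j)s}Z_j+\sum_{j\ge m}T_{(2m-j)s}R_j.$$

The first sum is within distance $m2^mr6^{-m}\le re^{-L}$ of $\Sigma_D$. Adding the weighted bounds of Lemma 3.4 gives
$$\sum_{j\ge1}e^{\kappa j}\|R_j\|_2\le\sum_{j<m}e^{\kappa j}\|R_j\|_2.$$
After cancellation, $\sum_{j\ge m}e^{\kappa j}\|R_j\|_2\le\|M\|_2\le\sqrt r$. Since $\kappa m=2^J\ge L$, the second sum has norm at most $\sqrt r\,e^{-L}$. ∎

## 4 Symmetrizing Descriptions

Let $\mathcal C\subseteq\mathcal C'$ be nonempty compact convex invariant subsets of a $\mathsf G$-representation $\mathbb V$. Suppose that a set $\mathcal S$ between them has a description of size $r\ge2$. Let $\mathcal F$ be the set of affine functions on $\mathbb V$ with values in $[0,1]$ on $\mathcal C'$. This set is $\mathsf G$-invariant and closed under $f\mapsto1-f$.

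**Lemma 4.1.** *There are $r'\le r+1$ and matrices $M_\xi,N_f\in\mathbb S^{r'}_+$, for $\xi\in\mathcal C$ and $f\in\mathcal F$, such that*
$$f(\xi)=\langle M_\xi,N_f\rangle,\qquad\operatorname{Tr}M_\xi\le1,\qquad\operatorname{Tr}N_f\le r'.$$

*Proof.* Each $f\in\mathcal F$ is nonnegative on $\mathcal S$. The factorization theorem [7, 15] therefore gives positive semidefinite factors of size at most $r+1$ satisfying the first identity. (Apply semidefinite duality on the smallest face containing the feasible matrices, and add one diagonal entry for constants.)

Choose a factorization of least size $r'$. Neither family then has a common kernel. Hence the closed convex hull of the $N_f$ is compact and contains a positive definite matrix. Applying a congruence to the $N_f$ and the dual congruence to the $M_\xi$, we may assume that $I$ maximizes the determinant on this hull. First-order optimality gives $\operatorname{Tr}N_f\le r'$. Since $I$ belongs to the hull, $\langle M_\xi,I\rangle\le1$. ∎

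**Theorem 4.2.** *Let $\mathsf G$ have a noise with mixing time $t_*$. Let $0<t\le t_*$ satisfy $t\lambda(\pi)\le1$ for every irreducible $\pi$ in $\mathbb V$, and let $0<\delta\le1/2$. Put $L=\log(2(r+1)^2/\delta)$ and $D=cL(\log L)^2t_*/t^2$. Let $\mathcal Q$ be the span of the products of two elements of $\mathcal P_D$.*

*(a) There is a set $\mathcal K_0$ with*
$$T_t\mathcal C\subseteq\mathcal K_0\subseteq\mathcal C'+\delta(\mathcal C'-\mathcal C')$$
*that has an equivariant description of size $O(r^2(\dim\mathcal P_D)^2)$. The spaces $\mathbb W,\mathbb E,\mathbb U$ of this description embed in sums of copies of $\mathcal P_D\otimes\mathcal P_D$.*

*(b) For $\xi\in\mathcal C$ and $f\in\mathcal F$, the function $\sigma\mapsto f(\sigma T_t\xi)+\delta$ is a sum of squares of elements of $\mathcal Q$.*

*Proof.* Take the factors from Lemma 4.1, and let $\mathbb L$ be the linear span of the triples $(M_\xi,\xi,1)$ with $\xi\in\mathcal C$. Define $\mathcal K_0$ to be the set of $x\in\mathbb V$ for which there are $H\in\mathcal Q\otimes\mathbb S^{r'}$ and $Z\in\Sigma_D$ with
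$$(H(g),gx,1)\in\mathbb L\quad\text{for all }g\in\mathsf G,\qquad\|H-Z\|_2\le\delta/r'. \tag{7}$$

Since $D\ge1/t$, the constants and the matrix coefficients of $\mathbb V$ lie in $\mathcal P_D\subseteq\mathcal Q$. The first condition in (7) is therefore a linear equation with values in a sum of copies of $\mathcal Q$. Membership in $\Sigma_D$ uses a positive semidefinite matrix on $\mathcal P_D\otimes\mathbb R^{r'}$. The norm bound is a Schur complement condition on $\mathbb R\oplus(\mathcal Q\otimes\mathbb S^{r'})$. All these conditions are equivariant when $\mathsf G$ acts on functions by right translation and trivially on $\mathbb R^{r'}$. This proves the assertions about the description.

*The first inclusion.* Given $\xi\in\mathcal C$, choose a measurable $M\colon\mathsf G\to\mathbb S^{r'}_+$ with $\operatorname{Tr}M(g)\le1$ and $(M(g),g\xi,1)\in\mathbb L$. Such a selection exists because these conditions define a compact set of pairs $(g,M)$ with nonempty fibers over $\mathsf G$. Averaging gives $(T_tM(g),gT_t\xi,1)\in\mathbb L$.

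Let $H$ be the orthogonal projection of $T_tM$ onto $\mathcal Q\otimes\mathbb S^{r'}$. Projection onto $\mathcal Q$ preserves $\mathbb L$-valued functions and fixes the last two coordinates of our triple. So $H$ satisfies the first condition in (7) with $x=T_t\xi$. Theorem 3.1 gives $Z\in\Sigma_D$ with
$$\|H-Z\|_2\le\|T_tM-Z\|_2\le2r'e^{-L}\le\delta/r'.$$
Thus $T_t\xi\in\mathcal K_0$.

*The second inclusion and (b).* Let $(x,H,Z)$ satisfy (7), and let $f\in\mathcal F$. Choose measurably $N(g)\succeq0$ with $\operatorname{Tr}N(g)\le r'$ and
$$\langle Y,N(g)\rangle=f(g^{-1}y)\quad\text{whenever }(Y,y,1)\in\mathbb L.$$
This is possible because $N_{f\circ g^{-1}}$ has these properties. Put $E_\sigma(g)=(H-Z)(g\sigma)$. For every $\sigma\in\mathsf G$,
$$f(\sigma x)=\int\langle H(g\sigma),N(g)\rangle\,dg=\int\langle Z(g\sigma),N(g)\rangle\,dg+\langle E_\sigma,N\rangle.$$

The first term on the right is a sum of squares of elements of $\mathcal P_D$, as a function of $\sigma$. For the second term, take $a=r'/\sqrt\delta$ and write
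$$\langle E_\sigma,N\rangle+\delta=\tfrac12\|aE_\sigma+a^{-1}N\|_2^2+\Big(\delta-\tfrac12a^2\|H-Z\|_2^2-\tfrac12a^{-2}\|N\|_2^2\Big).$$
The constant in parentheses is nonnegative, and the squared norm is a sum of squares of elements of $\mathcal Q$. So $f(\sigma x)+\delta$ is such a sum of squares. Taking $x=T_t\xi$ proves (b).

In particular, $f(x)\ge-\delta$ for all $f\in\mathcal F$. Hence no linear functional exceeds its maximum on $\mathcal C'$ at $x$ by more than $\delta$ times its width on $\mathcal C'$. This is the second inclusion. ∎

**Proof (Theorem 1.3).** Use the noise from Proposition 2.2. Apply Theorem 4.2 with $\delta=\varepsilon/4$ and $t=\varepsilon/(4b_k+10k^2)$. For a suitable $c_k$ we have $2D\le d$.

By Proposition 2.2(a), $\mathcal P_D$ consists of polynomials of degree at most $D$. As a representation it has degree at most $D$, and its dimension is at most $(n+1)^{2D}$. The description of $\mathcal K_0$ thus has degree at most $d$ and size $n^{O(d)}$.

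Put $\mathcal K=T_t^{-1}\mathcal K_0$. It contains $\mathcal C$ and has an equivariant description of the same degree and size. The set $\mathcal C''=\mathcal C'+\delta(\mathcal C'-\mathcal C')$ is convex and invariant. Proposition 2.2(c), with $\eta\le\varepsilon/4$, gives
$$\mathcal K\subseteq(1+\eta)\mathcal C''-\eta\,\mathcal C''=\mathcal C'+(\delta+\eta+2\delta\eta)(\mathcal C'-\mathcal C').$$
Since $\delta+\eta+2\delta\eta\le\varepsilon$, this proves (a).

For (b), write $\psi_f(\sigma)=f(\sigma T_t\xi)+\delta$. The same measures give
$$f(g\xi)+\delta+\eta+2\delta\eta=\int\psi_f(g\sigma)\,d\nu_+(\sigma)+\int\psi_{1-f}(g\sigma)\,d\nu_-(\sigma).$$
By Theorem 4.2(b), the right side is a sum of squares of elements of $\mathcal Q$. These are polynomials of degree at most $d$. ∎

**Proof (Corollary 1.4).** Apply Theorem 1.3 for each $n\le N$. After padding with zeros, we may use the same number of copies of $(\mathbb R\oplus\mathbb R^n)^{\otimes d}$ for each description space in all these dimensions.

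For the three groups in question, equivariant maps between tensor spaces are spanned by maps whose entries are products of Kronecker deltas. These are indexed by set partitions, even set partitions, and pairings, respectively. Each is defined for all $n$ and is compatible with projection from dimension $n+1$ to $n$. By Lagrange interpolation of the coefficients, the affine maps in our descriptions have the form
$$\sum_{j=0}^Nn^j\,\ell_n^{(j)}(x,y),$$
where each sequence $\{\ell_n^{(j)}\}_n$ has dimension-free data.

It remains to express multiplication by $n$. Given a tensor $Y$, introduce a variable $Y'$ with the equation $Y'=Y\otimes I_n$. The partial trace of $Y'$ is $nY$, and both operations are dimension-free. Horner's rule now gives the required description. It adds only variables and linear equations, all of tensor order $O(d)$. ∎

## 5 Examples

### 5.1 Convex Graph Invariants and Counting Logic

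**Lemma 5.1.** *Let $\mathbb V$ be a sum of copies of $(\mathbb R^n)^{\otimes k}$. Suppose $\mathcal K\subseteq\mathbb V$ has an $\mathsf S_n$-equivariant description of degree at most $d$, where $d\ge k$. If $X\equiv_{3d}X'$, then $h_{\mathcal K}(X)=h_{\mathcal K}(X')$.*

*Proof.* After padding, we may take $\mathbb W,\mathbb E,\mathbb U$ to be sums of copies of $(\mathbb R^n)^{\otimes d}$.

For $j\le3d$, the *type* of a $j$-tuple in a structure is the set of formulas of $3d$-variable counting logic that it satisfies. Since $X\equiv_{3d}X'$, each type occurs equally often in the two structures. Let $\mathcal T_j$ and $\mathcal T_j'$ be the spaces of functions on $[n]^j$ that are constant on types in $X$ and $X'$, respectively. Matching types gives an isometry $\iota\colon\mathcal T_j\to\mathcal T_j'$. Let $\Phi$ be orthogonal projection onto $\mathcal T_j$ followed by $\iota$, applied to each copy separately. Then $\langle\Phi x,X'\rangle=\langle x,X\rangle$ for $x\in\mathbb V$.

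Consider an equivariant map from tensors of order $i$ to tensors of order $j$, where $i+j\le3d$. Its entries depend only on equality patterns. So its value on the indicator of a type is determined by counts expressible with $i+j$ variables. It therefore maps $\mathcal T_i$ into $\mathcal T_j$ and commutes with $\iota$. The same holds for its adjoint, so the map commutes with $\Phi$. In particular $\Phi$ commutes with $A$ and $B$, and fixes $u$.

Products of matrices indexed by $[n]^d$ are likewise determined by counts with $3d$ variables. Hence the block matrices with blocks in $\mathcal T_{2d}$ form a unital $*$-algebra, and $\iota$ is a $*$-isomorphism on it. Orthogonal projection onto such an algebra preserves positive semidefiniteness. Indeed, the negative part $P$ of the projection of $Y\succeq0$ lies in the algebra, so $-\|P\|^2=\langle Y,P\rangle\ge0$.

Thus $\Phi$ maps feasible pairs $(x,y)$ to feasible pairs, and $h_{\mathcal K}(X)\le h_{\mathcal K}(X')$. Exchanging $X$ and $X'$ gives equality. ∎

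**Proof (Theorem 1.5).** For the set $\mathcal K$ from Theorem 1.3, we have $h_{\mathcal C}(X)\le h_{\mathcal K}(X)=h_{\mathcal K}(X')$. Now use $\mathcal K\subseteq\mathcal C'+\varepsilon(\mathcal C'-\mathcal C')$. ∎

### 5.2 Sparse Systems of Equations

As in [5], a description can exploit asymmetry by handling all small subsets of coordinates through a short list of colorings.

**Proof (Proposition 1.6).** Atserias and Dawar [20] show that satisfiable systems of equations $z_a+z_b+z_c=e$ over $\mathbb F_2$ cannot be separated, in counting logic with sublinearly many variables, from systems that are at most $2/3$-satisfiable. So there is $\gamma>0$ such that, for infinitely many $\ell$, two such systems on $\ell$ unknowns are equivalent in the logic with $\lfloor\gamma\ell\rfloor$ variables.

Let $n=2^\ell$ and pad both systems with unused unknowns, which preserves the equivalence. Encode them by nonnegative vectors $X,X'\in\mathbb V=((\mathbb R^n)^{\otimes3})^2$ of total weight one, with $X$ satisfiable.

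For $z\in\mathbb F_2^n$, let $\xi(z)\in\mathbb V$ be the indicator of all equations that $z$ satisfies. We define three sets.

- $\mathcal C'$ consists of the nonnegative vectors dominated by a convex combination of the $\xi(z)$.
- $\mathcal C$ is the convex hull of the restrictions of the $\xi(z)$ to equations within an $\ell$-subset of $[n]$.
- $\mathcal S$ is defined like $\mathcal C'$, using only a list of assignments that realizes every pattern on every $\ell$-subset.

A random list of length $O(2^\ell\ell\log n)$ has the required property with positive probability. Hence $\mathcal C\subseteq\mathcal S\subseteq\mathcal C'$, and $\mathcal S$ has a linear description of size $O(n^3)$.

Any $\mathcal K$ as in the proposition satisfies $h_{\mathcal K}(X)\ge1$ and $h_{\mathcal K}(X')\le\frac54\cdot\frac23<1$. By Lemma 5.1, it has no equivariant description of degree at most $2j$, where $j=\lfloor\gamma\ell/6\rfloor$ and $\ell$ is large.

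Suppose that $\mathcal K$ has an equivariant description with $\dim\mathbb E<(\sqrt n/j)^j$. Consider an irreducible in $\mathbb E$. After transposing its Young diagram if necessary, its first row has length $a\ge\sqrt n$. If at least $j$ boxes lie below that row, the subdiagram formed by the row and $j$ of those boxes has at least $\binom aj\ge(\sqrt n/j)^j$ standard tableaux. This is impossible. Therefore
$$\mathbb E=\mathbb E_1\oplus(\mathrm{sgn}\otimes\mathbb E_2),$$
where $\mathbb E_1$ and $\mathbb E_2$ have degree at most $j$.

Apply to the whole description the isotypic projection onto degree at most $2j$. It commutes with $A$ and $B$, and fixes $\mathbb V$ and $u$. On $\mathrm{Sym}^2(\mathbb E)$ it keeps the two diagonal blocks. It deletes the off-diagonal block, whose irreducibles have first column of length at least $n-2j$. So it preserves the positive semidefinite cone.

The sign twist acts trivially on the diagonal blocks. We may therefore replace $\mathbb E$ by $\mathbb E_1\oplus\mathbb E_2$, and $\mathbb W,\mathbb U$ by their projections. This gives a description of $\mathcal K$ of degree at most $2j$, a contradiction. Hence $\dim\mathbb E\ge(\sqrt n/j)^j=n^{\Omega(\log n)}$. ∎

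## 6 Conclusions and Future Work

We showed that an arbitrary semidefinite description of an invariant convex set can be made equivariant, at the cost of a small error and a quasi-polynomial increase in size. At fixed accuracy, dimension-free descriptions, sums of squares and counting logic therefore govern the power of semidefinite programs with no symmetry at all. Several questions remain.

**(Exact descriptions)** Does a quasi-polynomial bound hold with no error for $\mathsf S_n$ or $\mathsf O_n$? The parity polytope rules this out for $\mathsf D_n$.

**(Linear programs)** Our construction produces a semidefinite description even when it starts from a linear one. Can linear descriptions be symmetrized within linear programming?

**(The exponent)** At fixed accuracy, is degree $O(\log r)$ always sufficient?
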